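\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{combelow}

\newtheorem*{lemma*}{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\rmap}{\longrightarrow}
\newcommand{\st}[1]{\langle #1\rangle}

\begin{document}

\title[On plane fields of high codimension]{On the integrability up to homotopy of plane fields of high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a manifold of dimension at least $4k-2$ every field of $k$-planes is homotopic to a smooth
foliation. This extends Thurston's theorem on $2$-plane fields to all $k$, in the first third of the range predicted
by the Haefliger--Thurston conjecture.
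\end{abstract}

\maketitle

A field of $k$-planes on an $n$-manifold without boundary is called \emph{integrable up to homotopy} if it is
homotopic to the tangent bundle of a $C^\infty$ foliation. We write $q=n-k$ for its codimension.

The first obstruction was found by Bott \cite{Bott}: the real Pontryagin ring of the normal bundle of a foliation
vanishes above degree $2q$. Haefliger \cite{Haefliger} recast the question as a lifting problem. A \emph{Haefliger
structure} on a space consists of local continuous maps to $\R^q$, related by a cocycle of germs of smooth
diffeomorphisms; the derivative of the cocycle defines its normal bundle. These structures have a classifying space
$B\Gamma_q$, and he proved that the homotopy fibre of $B\Gamma_q\to BO(q)$ is $q$-connected. Thurston
\cite{Thurston.codim} showed that, for $q\geq 2$, a plane field is integrable up to homotopy if and only if its
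normal bundle is that of a Haefliger structure. By \cite{Mather,Thurston.groups} the fibre is $(q+1)$-connected, so
all $2$-plane fields are integrable up to homotopy. The Haefliger--Thurston conjecture states that it is
$2q$-connected, which would give the same conclusion for $k\leq q+1$. In class $C^1$ the fibre is contractible
\cite{Tsuboi}. In the smooth case, the closest results we know concern cohomology or cobordism
\cite{BottHeitsch,Nariman.stable,Nariman.flat}. To our knowledge, there was no $k\geq 3$ for which all $k$-plane
fields of large codimension were known to be integrable up to homotopy.

One step of our proof resembles an argument of M\u{a}rcu\cb{t} and Osorno Torres \cite{MOT}. They remove the pole of a log
symplectic form by subtracting $\chi(t)\,\alpha_0\wedge dt/t$. Cutting off the polar term does not spoil closedness,
because $\chi$ depends only on the coordinate $t$. We treat in a similar way the flat connections that a line bundle
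has away from the zeros of a section. Their polar terms are cut off by functions of the \emph{transverse} coordinates
of the Haefliger structure under construction, and this does not spoil flatness along its leaves. The rest of the
proof reduces an arbitrary vector bundle to this situation.

The outcome is the following statement.

\begin{theorem*}
Every real vector bundle of rank $q$ over a CW complex of dimension $d$, with $3d\leq 4q+2$, is the normal bundle of
a smooth Haefliger structure. Consequently, on a manifold of dimension $n\geq 4k-2$ every $k$-plane field is
integrable up to homotopy.
\end{theorem*}

This has a consequence in Poisson geometry. On an open manifold, a bivector of constant rank is homotopic through
such bivectors to a Poisson structure if and only if its image is integrable up to homotopy \cite{FF}. So for rank at
most $(n+2)/4$ there is no obstruction.

We begin with the cut-off construction. Below, $e^{2\pi i f}$ with $f\in\R^s$ acts diagonally on $\mathbb{C}^s$.

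\begin{lemma*}
Let $K$ be a CW complex with a Haefliger structure of codimension $r$, with local coordinates $y$ and normal bundle
$\mu$. Let $L_1,\ldots,L_s$ be Hermitian line bundles on $K$. Let $\lambda_0,\ldots,\lambda_s\geq 0$ be continuous
functions with sum $1$, and put $U_l=\{\lambda_l>0\}$. Assume that:
\begin{itemize}
\item on each of $U_1,\ldots,U_s$ all the line bundles are trivial;
\item on $U_0$ there are local unitary frames of the line bundles in which $\mu\oplus L_1\oplus\cdots\oplus L_s$ is
the normal bundle of a Haefliger structure with coordinates $(y,0)$ and transition germs of the form
$(y,w)\mapsto(g(y),e^{2\pi i f(y)}w)$, where the germs $g$ are the given ones.
\end{itemize}
Then $\mu\oplus L_1\oplus\cdots\oplus L_s$ is the normal bundle of a Haefliger structure on $K$, which restricts to
the one above on $\{\lambda_0=1\}$.
\end{lemma*}

\begin{proof}
Choose a smooth partition of unity $\rho_0,\ldots,\rho_s$ on $\R^s$ with
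\[\mathrm{supp}\,\rho_0\subset\{t_1+\cdots+t_s<1\},\qquad \mathrm{supp}\,\rho_l\subset\{t_l>0\}\quad (l\geq 1).\]
Put $\lambda=(\lambda_1,\ldots,\lambda_s)$. The closed set $K_l=\lambda^{-1}(\mathrm{supp}\,\rho_l)$ lies in $U_l$.
For $l\geq 1$ fix a unitary frame $e_l$ of $(L_1,\ldots,L_s)$ over $U_l$. The $l$-th vector of $e_l$, multiplied by
$\sqrt{\lambda_l}$, extends by zero to a section of $L_l$. Together these form a section $\xi$ of $\bigoplus L_l$.

Cover $K$ by small open sets, each contained in $U_l$ if it meets $K_l$. On such a set choose a chart $y$, an
auxiliary unitary frame $e_*$ and, if the set meets $K_0$, one of the given frames $e_0$. For those $l$ for which it
meets $K_l$, write $e_l=e^{2\pi i\theta_l}e_*$ with $\theta_l$ continuous and $\R^s$-valued. Define a new frame by
\[e=e^{2\pi i\sum_l\rho_l(\lambda)\theta_l}\,e_*,\]
and let $w\in\mathbb{C}^s$ be the coordinates of $\xi$ in this frame. Then $t:=(|w_1|^2,\ldots,|w_s|^2)$ equals
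$\lambda$. We take $(y,w)$ as the new local coordinates.

Adding the same function to all the $\theta_l$ while changing $e_*$ accordingly does not affect $e$, since
$\sum\rho_l=1$. Apart from this, two sets of choices differ by subtracting some $f(y)$ from $\theta_0$ and a locally
constant $n_l\in\Z^s$ from each $\theta_l$, $l\geq 1$. So the coordinates are related by
\[(y,w)\mapsto\big(g(y),e^{2\pi i h(y,t)}w\big),\qquad h=\rho_0(t)f(y)+\sum_{l\geq 1}\rho_l(t)n_l.\]
At a point outside $K_l$ the germ of $\rho_l$ is zero, and the $l$-th term is omitted. These are germs of smooth
diffeomorphisms, because they preserve $t$. The data $(f,n_1,\ldots,n_s)$ are additive under composition, up to a
common integer vector which does not affect $e^{2\pi i h}$. Hence the germs form a cocycle. Where $\lambda_0=1$ we
have $w=0$ and $h=f$.

The derivative of a transition germ is
\[(\dot y,\dot w)\mapsto\big(dg(\dot y),\ e^{2\pi i h}(\dot w+2\pi i\,dh(\dot y,\dot t)\,w)\big),\qquad
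\dot t_l=2\,\mathrm{Re}(\bar w_l\dot w_l).\]
Multiply the term containing $dh$ by a parameter in $[0,1]$. The resulting maps still preserve $\dot t$, so they are
invertible and form a cocycle. For the value $0$ this is the cocycle of $\mu\oplus L_1\oplus\cdots\oplus L_s$ in the
frames $e$.
\end{proof}

\begin{proof}[Proof of the theorem]
The second statement follows from the first, with $d=n$, by Thurston's theorem quoted above (line fields are always
integrable). Let $\nu$ be the bundle and $Y$ its base. If $d\leq q+1$, Haefliger's connectivity result applies.
Assume that $d\geq q+2$, so that $q\geq 4$, and put
\[s=\lfloor d/4\rfloor,\qquad r=q-2s=2j+\delta\ \ (\delta\in\{0,1\}),\qquad m=2r+2s+1.\]
Then $s\geq 1$, $r\geq 0$, and
\begin{equation}\label{range}
4(s+1)>d,\qquad m\geq 2q+1-d/2\geq d.
\end{equation}

\smallskip
\noindent\emph{Step 1: passing to spectra.}
We use parametrized spectra \cite{MS}. Maps of spaces are tacitly replaced by fibrations, and the pullback of a
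spectrum is denoted by the same letter. For $E\to X$, let $\st{E}$ be the fibrewise suspension spectrum of $E_+$. It
sits in a cofibre sequence over $X$,
\[\st{E}\stackrel{\varepsilon}{\rmap}\Sph\stackrel{\gamma(E)}{\rmap}C(E),\]
where $\Sph$ is the sphere spectrum. If the fibres of $E$ are $c$-connected and $X$ is a complex of dimension at most
$2c+1$, then $E$ has a section if and only if $\gamma(E)$ is null \cite{KW}. Put $A=\st{B\Gamma_q}$, a spectrum over
$BO(q)$. As $d\leq 2q+1$, it suffices to find a map $u:\Sph\to A$ over $Y$ such that $\varepsilon u$ is an equivalence.

Let $\iota:\M\to\Sph$ be the fibre of the rationalization $\Sph\to\Sph_\Q$. The spectrum $\M$ has cells in dimensions
$-1$ and $0$, it has no nontrivial maps to rational spectra, and $\M\wedge\M\simeq\M$. For a space $X$ over $BO(q)$,
call a map $\sigma:\M\to A$ over $X$ a \emph{torsion section} if $\varepsilon\sigma\simeq\iota$. It extends to a map
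$u:\Sph\to A$ if and only if the composite
\[o(\sigma):\Sph_\Q[-1]\rmap\M\rmap A\]
is null. In that case $\varepsilon u-\mathrm{id}$ factors through $\Sph_\Q$, so it has degree zero on the fibres, and
$\varepsilon u$ is an equivalence. Thus we need a torsion section over $Y$ with $o(\sigma)=0$.

Torsion sections arise as follows. Suppose that $C(E)$ is rational; this holds if the fibre of $E\to X$ is a
$K(H,1)$ with $H$ a $\Q$-vector space. Suppose also that the pullback to $E$ of the vector bundle on $X$ is the normal
bundle of a given Haefliger structure. Then $\iota$ lifts uniquely to $\st{E}$, and composing with $\st{E}\to A$
gives a torsion section $\sigma_E$. By uniqueness of the lift:
\begin{itemize}
\item[(a)] $\sigma_E$ is natural under pullback, and $\sigma_{E'}\simeq\sigma_E$ if there is a map $E'\to E$ over
$X$ that respects the Haefliger structures;
\item[(b)] for a direct sum of bundles with the product Haefliger structure, $\sigma_{E\times E'}$ is the product of
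$\sigma_E$ and $\sigma_{E'}$;
\item[(c)] $o(\sigma_E)=0$ if $\varepsilon:\st{E}\to\Sph$ has a right inverse.
\end{itemize}
A flat vector bundle will always be given the Haefliger structure with coordinates $0$ and linear transition germs.

\smallskip
\noindent\emph{Step 2: a universal torsion section.}
Here we follow the idea, used in \cite{Milnor.discrete,Nariman.stable}, of combining flat bundles with the transfer.
Let $T'\subset O(q)$ be the standard maximal torus and $N$ its normalizer, which is a semidirect product of $T'$ with
a finite group. Replacing $T'$ by its torsion subgroup $T'_{\rm tor}$ gives a discrete group $N_{\rm tor}$. The fibre
of $BN_{\rm tor}\to BN$ is a $K(\Q^{j+s},1)$, so Step 1 provides a torsion section over $BN$. We regard it as a map
$\M\wedge\st{BN}\to A$ over $BO(q)$.

Let $\tau:\Sph\to\st{BN}$ be the Becker--Gottlieb transfer \cite{BG}. On the fibres, $\varepsilon\tau$ has degree
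$\chi(O(q)/N)=1$. After composing $\tau$ with the inverse of this equivalence, we obtain a torsion section over all
of $BO(q)$:
\[\sigma:\M\stackrel{1\wedge\tau}{\rmap}\M\wedge\st{BN}\rmap A.\]
We claim that
\begin{equation}\label{torus}
\sigma|_{BT'}\simeq\sigma_{BT'_{\rm tor}}.
\end{equation}
This is an instance of the localization of the transfer \cite{BM}. Indeed, $\tau$ is the Pontryagin--Thom collapse
for an equivariant embedding of $O(q)/N$ in a representation, followed by the zero section of the tangent bundle.
Deform the zero section to large multiples of the vector field generated by a generic element of the Lie algebra of
$T'$. This field is $T'$-invariant and vanishes only at the coset $N$, the unique fixed point. Its linearization there
is skew and invertible, so the straight path to the identity consists of equivariant isomorphisms. Hence, over $BT'$,
the transfer is homotopic to the section given by the fixed point. As $BN_{\rm tor}$ pulls back to $BT'_{\rm tor}$,
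this proves (\ref{torus}).

\smallskip
\noindent\emph{Step 3: reduction to a model.}
Call $E\to X$ \emph{$\Q$-split} if $\st{E}\wedge\Sph_\Q\to\Sph_\Q$ has a right inverse. This property is preserved by
compositions and pullbacks, and it passes from $E$ to any space over $X$ to which $E$ maps. If it holds, then a map
out of $\Sph_\Q[-1]$ that becomes null over $E$ is null over $X$. Poincar\'e duality gives two examples:
\begin{itemize}
\item a smooth fibre bundle with closed oriented fibres, if it has a rational cohomology class whose fibre integral
is a nonzero constant (use duality along the fibres);
\item a map of nonzero degree between closed connected oriented manifolds (use duality on the target, and the
fundamental class of the source).
\end{itemize}

Fix a closed connected oriented surface $\Sigma$ with a flat plane bundle of nonzero Euler number, as in
\cite{Milnor.flat}, but with holonomy in $SL_2(\Q)$. If there were none, the Euler class would vanish in
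$H^2(SL_2(\Q);\Q)$. The preimage of $SL_2(\Q)$ in the universal cover of $SL_2(\R)$ would then have a homomorphism to
$\Q$ that is injective on the deck group. The canonical lift of a rational unipotent triangular matrix is conjugate
to its fourth power, so it would be killed. This is impossible: the quarter turn is a product of three such matrices,
and the fourth power of any of its lifts is a nontrivial deck transformation.

The group $\Pi=\pi_1(\Sigma^j)$ acts on $V=(\Q^2)^j\oplus\Q^\delta$, and defines a flat bundle $V_\R$ of rank $r$ over
$\Sigma^j=B\Pi$. Let $T=(\R/\Z)^s$, let $Z$ be the $m$-skeleton of $BT$, and let $L_1,\ldots,L_s$ be the universal
line bundles. Our model is
\[X=\Sigma^j\times Z,\qquad\text{with the bundle}\quad V_\R\oplus L_1\oplus\cdots\oplus L_s.\]
We claim that $Y\times_{BO(q)}X\to Y$ is $\Q$-split.

First pass to the orientation cover of $\nu$. By (\ref{range}), the rational Pontryagin classes $p_a(\nu)$ vanish
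for $a>s$. Consider, over any base, an oriented bundle $\nu'$ of rank $q'=2a+\delta\geq 4$ with $p_a(\nu')=0$. On the
bundle of oriented planes in $\nu'$, let $L$ be the tautological plane bundle and $x$ its Euler class. The class
\[v=x^{\delta}\,p_{a-1}(L^\perp)\]
satisfies $x^2v=x^\delta p_a(\nu')=0$. The fibre is a complex quadric of dimension $q'-2$, on which $v$ restricts to
$\pm x^{q'-2}\neq 0$. The sphere bundle $S(L\oplus L)$ has Euler class $x^2$, so by the Gysin sequence $v$ is the fibre
integral of a class on $S(L\oplus L)$. Therefore $S(L\oplus L)$ is $\Q$-split over the base of $\nu'$.

Over $S(L\oplus L)$ we have $x^2=0$, so $L^\perp$ has the same Pontryagin classes as $\nu'$. Moreover, $L$ has two
sections without common zeros, so it is pulled back from $\CP^1$. The flat bundle on $\Sigma$ is classified by a map
$\Sigma\to\CP^1$ of nonzero degree. Hence, after a further $\Q$-split pullback, $L$ comes from $\Sigma$.

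Apply this $j$ times, for $a=s+j,\ldots,s+1$. Then pass to the flag bundle of the remaining summand of rank
$2s+\delta$; it is $\Q$-split, by means of its vertical Euler class. This shows that
$Y\times_{BO(q)}(\Sigma^j\times BT)\to Y$ is $\Q$-split. Finally, $Z\to BT$ is $m$-connected and $d\leq m$, so the
splitting lifts to $Y\times_{BO(q)}X$. This proves the claim.

It is now enough to show that $o(\sigma)=0$ over $X$.

\smallskip
\noindent\emph{Step 4: the torsion section over the model.}
Let $E_0\to X$ be the pullback of $BT_{\rm tor}\to BT$. Over $E_0$ both $V_\R$ and the $L_l$ are flat, so we have a
torsion section $\sigma_{E_0}$. We claim that
\begin{equation}\label{compare}
\sigma|_X\simeq\sigma_{E_0}.
\end{equation}
The map $X\to BO(q)$ factors through $BT'$. By (\ref{torus}) and (b), both sides of (\ref{compare}) are products over
the plane summands, and they have the same factors for the $L_l$. Over each copy of $\Sigma$ we have to compare two
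torsion sections for a bundle of rank $2$. Their difference factors through the fibre of
$\st{B\Gamma_2}\to\Sph$, which is $2$-connected by Haefliger's result. Since $\Sigma$ has dimension $2$ and $\M$ has no
cells in positive dimensions, the difference is null. This proves (\ref{compare}).

By (a) and (c), it remains to factor $E_0\to X$ through a space $E$ such that $C(E)$ is rational, the Haefliger
structure of $E_0$ extends to $E$, and $\st{E}\to\Sph$ has a right inverse.

\smallskip
\noindent\emph{Step 5: twisting by affine functions.}
Let $F$ be the space of rational affine functions on $V$. The discrete group
\[G=(\Pi\ltimes V)\ltimes(F/\Z)^s\]
acts on $(V\otimes\R)\times T$: the first factor acts affinely on $V\otimes\R$, and the second by
$(y,\theta)\mapsto(y,\theta+f(y))$. Put $B=B(\Pi\ltimes V)$. Choose a section of the flat affine bundle over $B$,
equal to zero over $\Sigma^j\subset B$. This is a Haefliger structure on $B$ with normal bundle $V_\R$. Along the
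pullback of this section, the action of $G$ defines a principal $T$-bundle over $BG$. Its local frames have
transition functions $e^{2\pi i f(y)}$, as required on $U_0$ in the lemma.

Let $E_1\to B\times Z$ be the pullback of the resulting map $BG\to B\times BT$. Its fibre is a $K(F^s,1)$, so the
spectrum $C_1=C(E_1\to B\times Z)$ is rational. The inclusion $\Pi\times(\Q/\Z)^s\subset G$ induces a map
$E_0\to E_1$ over $X$. Denote by $\pi:B\times Z\to X$ the projection, and by $\pi_!$ the pushforward of spectra, so that
$\pi_!\Sph=\st{B\times Z}$. The inclusion $\Sigma^j\subset B$ gives a section $z:\Sph\to\pi_!\Sph$. We claim that
\begin{equation}\label{affine}
\pi_!\gamma(E_1)\circ z:\Sph\rmap\pi_!C_1\quad\text{is null over}\quad X'=\Sigma^j\times Z^{(2r+1)}.
\end{equation}
As $\pi_!C_1$ is rational, it suffices to lift $z$ rationally to $\st{E_1}$. The fibres over $X$ have
finite-dimensional rational homology, so we may dualize and work with cochains.

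Put $W=V\oplus(V^*)^s$. Let $y^1,\ldots,y^r$ be coordinates on $V$, and let $\alpha_{l,1},\ldots,\alpha_{l,r}$ be the
dual coordinates on the $l$-th copy of $V^*$. The group $\widetilde G=(\Pi\ltimes V)\ltimes F^s$ is a central
extension of $\Pi\ltimes W$ by the constants $\Q^s$. Up to a sign, which we absorb in the $\alpha_{l,i}$, its class is
given by the $\Pi$-invariant forms
\[\omega_l=\sum_i y^i\alpha_{l,i}\in\Lambda^2W^*.\]
We have $G=\widetilde G/\Z^s$, and the total space of the $T$-bundle over $BG$ is $B\widetilde G$. Therefore $E_1$ is
the homotopy fibre of
\[(x_l-\omega_l)_l:B(\Pi\ltimes W)\times Z\rmap K(\Q^s,2),\qquad x_l=c_1(L_l).\]

Triangulate $X'$ so that its projection to $Z^{(2r+1)}$ is simplicial, and let $\mathcal A$ denote rational
polynomial forms on its simplices \cite{Sullivan}. Represent the $x_l$ by forms pulled back from $Z^{(2r+1)}$; then any
product of $r+1$ of them vanishes identically. Pulling back constant forms on $W$ to linear simplices gives a
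$\Pi$-equivariant quasi-isomorphism from $\Lambda W^*$ to the polynomial forms on the nerve of $W$. So the fibrewise
cochains of $E_1$ over $X'$ are modelled by
\[\mathcal A\otimes\Lambda W^*\otimes\Lambda(\eta_1,\ldots,\eta_s),\qquad d\eta_l=x_l-\omega_l,\]
where $\Lambda W^*$ is regarded as a local system. Those of $B\times Z$ are modelled by the subalgebra
$\mathcal A\otimes\Lambda V^*$, and $z$ corresponds to its augmentation. We must extend this augmentation to a chain
map $\varphi$ with values in $\mathcal A$.

Introduce odd variables $\alpha_1,\ldots,\alpha_r$ dual to the $y^i$, and put $\omega=\sum y^i\alpha_i$. Define a
$GL(V)$-invariant functional $\psi$ on $\Lambda(y,\alpha)$ to be zero in odd degrees, and by
\[b\,\omega^{r-a}=\psi(b)\,\omega^r\qquad\text{for }b\text{ of degree }2a.\]
It vanishes on a monomial unless this contains equally many $y$'s and $\alpha$'s. Also $\psi(1)=1$, and
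$\psi(\omega b)=\psi(b)$ unless $b$ has degree $2r$. Let $\varphi$ be the $\mathcal A$-linear map obtained by
substituting
\[\eta_l\mapsto 0,\qquad\alpha_{l,i}\mapsto x_l\,\alpha_i,\]
and then applying $\psi$. It preserves degrees and extends the augmentation. The substitution sends $\omega_l$ to
$x_l\omega$. Hence, for any $b$, the form $\varphi((x_l-\omega_l)b)$ is a sum of terms containing $r+1$ factors from
among $x_1,\ldots,x_s$, and so it is zero. Thus $\varphi$ kills the differential ideal generated by the $\eta_l$, and
it is a chain map. This proves (\ref{affine}).

\smallskip
\noindent\emph{Step 6: cutting off.}
Let $P\to B\times Z$ be the principal $T$-bundle of $(L_1,\ldots,L_s)$. As in Schwarz's theory of the genus
\cite{Schwarz}, form the fibrewise join over $B\times Z$,
\[E=E_1*\underbrace{P*\cdots*P}_{s}.\]
It has join coordinates $\lambda_0,\ldots,\lambda_s$. The set $\{\lambda_0>0\}$ maps to $E_1$, and for $l\geq 1$ the set
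$\{\lambda_l>0\}$ maps to $P$, which trivializes the line bundles there. So the lemma applies, on a CW model of $E$,
to the Haefliger structure pulled back from $B$. It gives a Haefliger structure on $E$ with normal bundle
$V_\R\oplus L_1\oplus\cdots\oplus L_s$. Its pullback along $E_0\to E_1\subset E$ is the flat one.

Over $B\times Z$, the cofibre and the map $\gamma$ of a join are the smash products of those of its factors:
\[C(E\to B\times Z)=C_1\wedge C(P)^{\wedge s},\qquad\gamma(E)=\gamma(E_1)\wedge\gamma(P)^{\wedge s}.\]
This cofibre is rational, and so is that of $\pi$, whose fibre is a $K(V,1)$. Hence $C(E\to X)$ is rational.

Since $P$ is pulled back from $Z$, the obstruction to lifting $z$ to $\st{E}$ over $X$ is the product
\[\big(\pi_!\gamma(E_1)\circ z\big)\wedge\gamma(P)^{\wedge s}:\Sph\rmap\pi_!C_1\wedge C(P)^{\wedge s}.\]
The first factor is null over $\Sigma^j\times Z^{(2r+1)}$, by (\ref{affine}). Each of the others is null over
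$\Sigma^j\times Z^{(1)}$, where $P$ has a section. Now $\dim Z\leq m<(2r+2)+2s$. So a cellular approximation of the
diagonal $Z\to Z^{s+1}$ lands in the subcomplex where either the first coordinate lies in $Z^{(2r+1)}$ or another one
lies in $Z^{(1)}$. Therefore the product is null, and $z$ lifts to a right inverse of $\st{E}\to\Sph$.

The space $E$ has all the properties required at the end of Step 4. Thus $o(\sigma)$ vanishes over $X$, hence over
$Y$ by Step 3, and by Step 1 the bundle $\nu$ lifts to $B\Gamma_q$.
\end{proof}

\begin{remark*}\rm
The only information about the homotopy groups of $B\Gamma_q$ that enters the proof is Haefliger's connectivity
result. In particular, the argument does not show that any further homotopy group of the fibre vanishes, and the
Haefliger--Thurston conjecture itself is not settled here. The restriction $k\leq(q+2)/3$, in place of the conjectured
$k\leq q+1$, comes from the two inequalities in (\ref{range}).
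\end{remark*}

\end{document}
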